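\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\VV}{\mathbb V}
\newcommand{\FF}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Conf}{Conf}

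\title[Higgs bundles outside type A]{Auxiliary spectral curves and non-abelian motives\\ for Higgs bundles outside type A}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Using auxiliary spectral curves and their gluing data, we show that the moduli space of $G$-Higgs bundles on a very general curve of genus at least three does not have an abelian motive, whenever $G$ has a simple factor which is not of type A. As applications, we show that for these groups the cohomology ring, the action of the mapping class group and the Frobenius eigenvalues cannot be obtained from the cohomology of curves, as they are for $GL(n)$ and $SL(n)$.
\end{abstract}

\maketitle

\section{Introduction}

The moduli space of Higgs bundles on a compact Riemann surface $\Sigma$ is best understood in type A, where its cohomology is assembled from that of curves. For $GL(n)$ in degree prime to $n$, tautological classes generate the cohomology ring \cite{Ma}, the Frobenius eigenvalues are monomials in the Weil numbers of the curve \cite{Sch}, and the motive is a direct factor of the motive of a power of $\Sigma$ \cite{HP1}. For $SL(n)$ one has to add \'etale covers of $\Sigma$, which also govern the action of the mapping class group \cite{La}. The motive is then still \emph{abelian}, that is, it lies in the thick tensor category generated by curves, and this is what allows Hoskins and Pepin Lehalleur to lift mirror symmetry to motives \cite{HP2}.

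Much less is known for a general reductive group $G$. The cohomology of the stack of $G$-bundles is tautological \cite{AB}. For Higgs bundles there are further classes when the centre is disconnected \cite{CNS}, as happens already for $SL(n)$, and Jakob and Yun have related the cohomology of parabolic $G$-Higgs moduli to the count of indecomposable $G$-bundles \cite{JY}. Whether the moduli space of $G$-Higgs bundles is still built from curves has, to our knowledge, been open for every simple group outside type A. This paper answers the question negatively for all of them (Theorem \ref{main}):

\begin{quote}\itshape
Let $G$ be a connected complex reductive group with a simple factor not of type A, and let $\Sigma$ be very general of genus $g\geq3$. Then no connected component of the moduli space of $G$-Higgs bundles on $\Sigma$ has an abelian motive. Neither its cohomology nor its intersection cohomology is a Hodge structure of abelian type.
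\end{quote}

\noindent The Hodge theory we need is reviewed in Section \ref{review}. The obstruction is the one with which Deligne showed that general surfaces of high degree are not of abelian type \cite[\S7]{D2}.

\smallbreak
\noindent{\bf The auxiliary spectral curve (Section \ref{spectral}).}
Baraglia and Schaposnik \cite{BS} study a map $W\to V\otimes K$ into an orthogonal bundle by separating it into three pieces:
\begin{itemize}
\item the quadratic form induced on $W$, whose determinant defines a double cover $C\to\Sigma$;
\item the orthogonal complement, which becomes an equivariant bundle on $C$;
\item finite extension data, through which the first two pieces are glued.
\end{itemize}
When the complement has rank two, it is a point of the Prym variety of $C$. They use this to describe generic fibres of the $SO(p+q,p)$ Hitchin map. We apply the idea inside the nilpotent cone, to fixed points of the $\C^*$-action, where it gives information on the cohomology of the whole moduli space. In every type other than A we find an open set of fixed points which is fibred over the space of double covers of $\Sigma$ with two branch points, or of triple covers in type $G_2$ (Theorem \ref{fixed}). For $SO(5,\C)$ these fixed points are closely related to the rank two quadratic pairs of Gothen and Oliveira \cite{GO}.

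\smallbreak
\noindent{\bf Extension data and degenerations (Sections \ref{hyper}--\ref{degeneration}).}
When $\Sigma$ acquires nodes, the auxiliary curve is in turn recovered from its pieces by finite extension data. These data are roots of explicit functions of the branch points. Their product gives the equation of an elliptic surface with $p_g=2$, or in type $G_2$ the integrand of a Dotsenko--Fateev integral. In both cases the monodromy is too large to come from abelian varieties.

\smallbreak
\noindent{\bf Some consequences (Section \ref{conclusion}).}
We deduce that the results on generators, mapping class groups and Frobenius eigenvalues recalled above do not extend beyond type A, even if arbitrary branched covers of $\Sigma$ are allowed.

\section{Higgs bundles and variations of Hodge structure}\label{review}

In what follows $\Sigma$ has genus $g\geq3$ and canonical bundle $K$. This section sets up the obstruction, and reduces it to a question about fixed points.

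\subsection{The moduli spaces}
For $d\in\pi_1(G)$, let $\M=\M^d_G(\Sigma)$ be the coarse moduli space of semistable $G$-Higgs bundles $(E,\Phi)$ of topological type $d$ \cite{Hi,S1}. These are the connected components of the full moduli space, and $\C^*$ acts on them by scaling $\Phi$. For semisimple $G$, the pair $(E,\Phi)$ is stable if $\deg\fp<0$ for every bundle $\fp\subset\ad E$ of proper parabolic subalgebras with $\Phi\in H^0(\fp\otimes K)$. Stable pairs have finite automorphism groups, and form an open set with finite quotient singularities.

We write $H^*_!$ for the image of $H^*_c\to H^*$. If $U\subset X$ is open, then $H^*_!(U)$ is a subquotient of $H^*_!(X)$.

We shall let $\Sigma$ vary over a smooth connected variety $S$ which dominates the moduli space of curves, and we freely replace $S$ by any such variety dominating it. All our constructions are algebraic in $\Sigma$. Hence, after such a replacement, the cohomology groups which appear are local systems on $S$, and the maps between them are maps of local systems.

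\begin{Definition}
For complex local systems on a smooth connected variety, we write $\mathbb L\prec\mathbb L'$ if, after some dominant base change, every irreducible constituent of $\mathbb L$ is a constituent of $\mathbb L'$.
\end{Definition}

\subsection{Variations of Shimura type}
A rational mixed Hodge structure $H$ is of \emph{abelian type} if $\Gr^WH$ lies in the Tannakian category generated by the $H^1$ of abelian varieties. The Hodge realization of an abelian motive has this property.

By an \emph{integral variation} we mean a direct sum of polarizable variations of pure $\mathbb Z$-Hodge structure, and by a \emph{variation} a complex direct summand of one. After shrinking $S$, both $\Gr^WH^*(\M)$ and $\Gr^WI\!H^*(\M)$ are integral variations \cite{Sa}. The \emph{monodromy algebra} $\fh$ of a variation is the Lie algebra of the Zariski closure of its monodromy group. We use two standard facts.
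\begin{itemize}
\item[(H1)] A variation is a sum $\bigoplus\mathbb L_i\otimes W_i$, where the $\mathbb L_i$ are variations with irreducible monodromy and the $W_i$ are constant. The Hodge filtration of $\mathbb L_i$ is determined by its monodromy, up to a shift \cite[1.13]{D3}.
\item[(H2)] For an integral variation $\HH$ there is a subvariation $\mathfrak m\subset\End\HH$ whose fibre at a very general point is the Lie algebra of the Mumford--Tate group. It contains $\fh$ as a semisimple ideal, so $\fh$ is also a subvariation \cite{An,CDK,D2}.
\end{itemize}

\begin{Definition}
A variation is of \emph{Shimura type} if its Hodge filtration satisfies, at every point,
\begin{equation}\label{star}
\fh\cdot F^p\subset F^{p-1}\qquad\text{for all }p.
\end{equation}
\end{Definition}

A dominant base change replaces the monodromy group by a subgroup of finite index, and \eqref{star} is a closed condition. Thus being of Shimura type is unaffected by dominant base change.

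\begin{Lemma}\label{shimura}
Let $\VV$ and $\HH$ be variations.
\begin{itemize}
\item[(a)] If $\VV\prec\HH$ and $\HH$ is of Shimura type, then so is $\VV$.
\item[(b)] If $\HH$ is integral and not of Shimura type, then its very general fibre is not of abelian type.
\end{itemize}
\end{Lemma}

\begin{proof}
In (H1), the monodromy algebra of the sum surjects onto that of each $\mathbb L_i$. Hence \eqref{star} holds for the sum exactly when it holds for every $\mathbb L_i$. As \eqref{star} is insensitive to shifts, (a) follows.

For (b), suppose that the fibre at a point as in (H2) is of abelian type. There $\mathfrak m$ is a subquotient of $\End H^1(A)$ for some abelian variety $A$, so it only has Hodge types $(-1,1)$, $(0,0)$, $(1,-1)$. The Hodge numbers of $\mathfrak m$ are constant and $\fh\subset\mathfrak m$, which gives \eqref{star}.
\end{proof}

\begin{Lemma}\label{limit}
Let $D=\{t=0\}$ be a smooth connected divisor in a smooth variety $\bar S$. Let $\HH$ be an integral variation of Shimura type on $\bar S\setminus D$, with unipotent monodromy $\exp\mathsf N$ around $D$, and let $\psi\HH$ be its local system of nearby cycles. Then $\Gr^W\psi\HH$ is a variation of Shimura type on $D$.
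\end{Lemma}

\begin{proof}
By Schmid's theorems \cite{Sd} it is a variation, with Hodge filtration induced by
\[
F_\infty=\lim_{t\to0}\ \exp\Big(-\frac{\log t}{2\pi i}\,\mathsf N\Big)F_t .
\]
Since $\mathsf N\in\fh$, the filtrations on the right satisfy \eqref{star}, and therefore so does $F_\infty$. A loop in $D$ acts on $\psi\HH$ through a nearby loop in $\bar S\setminus D$, and commutes with $\mathsf N$. So the monodromy algebra of $\Gr^W\psi\HH$ is induced by elements of $\fh$ which preserve $W$, and the lemma follows.
\end{proof}

\subsection{Fixed points}
Following Hitchin \cite{Hi}, we approach the cohomology of $\M$ through the $\C^*$-action. An open part of the fixed locus will be enough.

\begin{Lemma}\label{localization}
Let $G$ be semisimple, and let $\cF\subset\M^{\C^*}$ be an open set of stable points. Then $H^*_!(\cF)\prec H^*(\M)$ and $H^*_!(\cF)\prec I\!H^*(\M)$.
\end{Lemma}

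\begin{proof}
Put $T=\C^*$, and let $\mathcal K$ be the constant sheaf or the intersection complex, normalized to be $\Q$ on the stable locus. The stabilizers on $\M\setminus\M^T$ are finite, so the generator of $H^2(BT)$ is nilpotent there. Hence $H^k_T(\M,\mathcal K)\cong H^k_T(\M^T,\mathcal K)$ for large $k$. The composition
\[
H^*_{c,T}(\cF)\longrightarrow H^*_T(\M^T,\mathcal K)\longrightarrow H^*_T(\cF)
\]
has image $H^*_!(\cF)\otimes H^*(BT)$. So each $H^j_!(\cF)$ is a subquotient of some $H^k_T(\M,\mathcal K)$. The latter is computed by a spectral sequence starting from $H^*(BT)\otimes H^*(\M,\mathcal K)$.
\end{proof}

\section{Spectral data for fixed points:\\ Binary forms, cubes and the auxiliary spectral curve}\label{spectral}

We now construct the open set to which Lemma \ref{localization} will be applied. In this section $G$ is simple, adjoint and not of type A. As in \cite{BCGT}, we describe fixed points through gradings of $\fg$.

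\subsection{The grading}
In types D and E, let $\alpha_0$ be the trivalent node of the Dynkin diagram and let $J=\{\beta_1,\beta_2,\beta_3\}$ be its neighbours, with $\beta_3$ an end node. In the other types, let $\alpha_0$ and $\beta_1$ be the long and the short root of the multiple bond, and put $J=\{\beta_1\}$. Let $m\in\{1,2,3\}$ be the multiplicity of the bond from $\alpha_0$ to $\beta_1$. Each $\beta_i$ has at most one further neighbour. When it exists we call it $\alpha_i$, and it is joined to $\beta_i$ by a simple bond.

Let $\zeta$ be the coweight equal to $0$ on $J$ and to $1$ on the other simple roots. It defines a grading $\fg=\bigoplus\fg_j$ and a Levi subgroup $G_0$. We have $\fg_1=\bigoplus R_\alpha$, where $\alpha$ runs over the simple roots outside $J$ and $R_\alpha$ is irreducible of lowest weight $\alpha$. Since $G$ is adjoint, $G_0$ acts faithfully on $\fg_1$, and it is generated by one $SL(2)$ for each $\beta_i$ together with independent scalings of the $R_\alpha$.

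Consider pairs $(E_0,\varphi)$, with $E_0$ a $G_0$-bundle and $\varphi=(\varphi_\alpha)\in H^0(E_0(\fg_1)\otimes K)$. Each defines a $G$-Higgs bundle $(E,\Phi)$ whose isomorphism class is fixed by $\C^*$. As the Brauer group of $\Sigma$ vanishes, $E_0$ is given by a rank two bundle $V_i$ for each $\beta_i$ and a line bundle $L_\alpha$ for each $\alpha\notin J$. Abbreviating the index $\alpha_i$ to $i$, we have
\[
\varphi_0\in H^0\Big(L_0\otimes\bigotimes_i\Sym^mV_i\Big),\qquad
\varphi_i\in H^0(L_i\otimes V_i),\qquad
\varphi_\alpha\in H^0(L_\alpha)\ \text{ otherwise.}
\]
Each $V_i$ may be twisted by a line bundle, provided that the $L_\alpha$ are changed so as to preserve the bundles displayed. The section $\varphi_0$ has a discriminant $a\in H^0(N^2)$, as follows:
\[
\begin{array}{c|c|c|c}
m&\text{types}&\varphi_0&N\\ \hline
1&D_n,\ E_6,\ E_7,\ E_8&2\times2\times2\text{ cube}&L_0^2\otimes\det V_1\otimes\det V_2\otimes\det V_3\\
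2&B_n,\ C_n,\ F_4&\text{binary quadratic form}&L_0\otimes\det V_1\\
3&G_2&\text{binary cubic form}&L_0^2\otimes(\det V_1)^3
\end{array}
\]

\begin{Definition}
The pair $(E_0,\varphi)$ is \emph{regular} if:
\begin{itemize}
\item $a$ has exactly two zeros, both simple, so that $\deg N=1$;
\item no $\varphi_i$ with $i\geq1$ is identically zero, and the remaining $\varphi_\alpha$ with $\alpha\ne\alpha_0$ vanish nowhere;
\item when $m=3$, the form $\varphi_0$ is irreducible over $\C(\Sigma)$.
\end{itemize}
\end{Definition}

\subsection{The auxiliary spectral curve}
Put $I=\{1,2\}$ if $m=1$, and $I=\{1\}$ if $m=2$.

\begin{Proposition}\label{data}
Isomorphism classes of regular pairs correspond, compatibly with families, to isomorphism classes of the following data.
\begin{itemize}
\item[(I)] For $m\le2$: a double cover $\pi:C\to\Sigma$ with two branch points and, for each $i\in I$, an effective divisor on $C$ if $\alpha_i$ exists, or a class in $\Pic(C)/\pi^*\Pic(\Sigma)$ if it does not.
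\item[(II)] For $m=3$: a smooth connected triple cover of $\Sigma$, simply branched at two points.
\end{itemize}
\end{Proposition}

\begin{proof}
A pair $(L_\alpha,\varphi_\alpha)$ with $\varphi_\alpha$ nowhere zero is canonically trivial. For $m\le2$, let $C=\{\eta^2=a\}\subset\mathrm{Tot}(N)$, which is smooth and connected. Giving $(N,a)$ is the same as giving the cover $C\to\Sigma$. By \cite{BNR}, rank two bundles $V$ with a traceless map $V\to V\otimes N$ of square $a$ are exactly the direct images of line bundles on $C$.

If $m=2$, then $L_0\otimes\Sym^2V_1=\End_0V_1\otimes N$ and $\varphi_0$ is such a map. So $(V_1,\varphi_0)$ amounts to a line bundle $\cL_1$ on $C$, with $V_1=\pi_*\cL_1$.

If $m=1$, we use Bhargava's interpretation of cubes \cite{Bh}. Contracting two copies of $\varphi_0$ along two of the factors gives sections $\mu_i$ of $\End_0V_i\otimes N$ for $i=1,2,3$. Suitably normalized, they satisfy
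\[
\mu_1^2=\mu_2^2=\mu_3^2=a,\qquad \mu_1\varphi_0=\mu_2\varphi_0=\mu_3\varphi_0 .
\]
Indeed, it suffices to check this on the dense set of cubes
\begin{equation}\label{cube}
v_1\otimes v_2\otimes v_3+v_1'\otimes v_2'\otimes v_3'
\end{equation}
with $(v_i,v_i')$ a basis of $V_i$, and there each $\mu_i$ is $\mathrm{diag}(1,-1)$. Twist $V_3$ so that $\varphi_0$ becomes a map $V_1\otimes V_2\to V_3$. Using $-\mu_1,-\mu_2,\mu_3$, write $V_i=\pi_*\cL_i$. The identities say that $\varphi_0$ is $\mathcal O_C$-bilinear, so it comes from a non-zero map $\cL_1\otimes\cL_2\to\cL_3$. Now
\[
\deg V_i=\deg\cL_i-1,\qquad \deg V_3-\deg V_1-\deg V_2=\deg N=1 .
\]
Hence $\deg\cL_3=\deg\cL_1+\deg\cL_2$, and the map is an isomorphism. Conversely, any $\cL_1,\cL_2$ give a cube with discriminant $a$, since locally this is the multiplication of $\mathcal O[\eta]/(\eta^2-a)$.

In both cases it remains to use the freedom to twist $V_i$ for $i\in I$. If $\alpha_i$ exists, we make $L_i$ trivial. Then $\varphi_i$ is a non-zero section of $\cL_i$, and $(\cL_i,\varphi_i)$ is an effective divisor. Otherwise $\cL_i$ is defined up to $\pi^*\Pic(\Sigma)$.

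If $m=3$, a unique twist gives $L_0=(\det V_1)^{-1}$. By Miranda's theorem \cite{Mi}, rank two bundles $V_1$ with a section of $\Sym^3V_1\otimes(\det V_1)^{-1}$ correspond to flat triple covers, with branch divisor given by $a$. The zeros of $a$ are simple exactly when the cover is smooth and simply branched, and then the form is irreducible exactly when the cover is connected.
\end{proof}

\begin{Remark}
In type B, the section $\varphi_0$ maps $N^{-1}$ into the rank three orthogonal bundle $\End_0V_1$. Proposition \ref{data} is then the case $p=1$, $q=2$ of \cite[\S\S4, 5, 7.1]{BS}, with $K$ replaced by the varying line bundle $N$.
\end{Remark}

For $m\le2$ we fix integers $k_i\in\{2,3,4,5\}$ for $i\in I$, and only consider regular pairs for which $\cL_i$ can be taken of degree $k_i$. The $i$-th datum in (I) is then a point of
\[
Q_i=\Sym^{k_i}C\qquad\text{or}\qquad Q_i=\Pic^{k_i}(C)/\pi^*\Pic^0(\Sigma).
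\]

\subsection{Stability}
Identify weights with coweights by the invariant inner product for which $(\beta_i,\beta_i)=2$. For a simple root $\alpha\notin J$, let $\bar\alpha$ be its projection to $J^\perp$, which is the average weight of $R_\alpha$. Thus
\[
\bar\alpha_0=\alpha_0+\tfrac m2\textstyle\sum\beta_i,\qquad \bar\alpha_i=\alpha_i+\tfrac12\beta_i,
\]
and $\bar\alpha=\alpha$ otherwise. Let $-u_\alpha$ be the slope of $E_0(R_\alpha)$. Then $2g-2-u_0$ equals $1$ if $m=2$, and $\frac12$ if $m\neq2$. Moreover $u_i=2g-2-\frac12(k_i-1)$, and the other $u_\alpha$ equal $2g-2$. Since $g\geq3$,
\begin{equation}\label{slopes}
u_\alpha>0\ \text{ for all }\alpha,\qquad u_0>\tfrac12m|J| .
\end{equation}

A Borel reduction of $E_0$ is a choice of line subbundles $\ell_i\subset V_i$. Setting $\sigma_i=2\deg\ell_i-\deg V_i$, its degree is the coweight
\begin{equation}\label{delta}
\delta=\tfrac12\sum_i\sigma_i\beta_i-\sum_\alpha x_\alpha\bar\alpha,\qquad\text{where}\quad \sum_{\alpha'}(\bar\alpha,\bar\alpha')\,x_{\alpha'}=u_\alpha .
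\end{equation}

\begin{Proposition}\label{stable}
The $G$-Higgs bundles defined by these regular pairs are stable.
\end{Proposition}

\begin{proof}
Let $\fp\subset\ad E$ be a bundle of proper parabolic subalgebras containing $\Phi$. Take its associated graded for the filtration defined by $\zeta$, and saturate it. The result is generically the limit of $\fp$ under the flow of $\zeta$. So it is again a bundle of parabolic subalgebras containing $\Phi$, and its degree is at least $\deg\fp$. We may therefore assume that $\fp$ is graded.

The fixed locus of $\zeta$ in a flag variety of $G$ is a disjoint union of flag varieties of $G_0$. Hence $\fp$ comes from a parabolic reduction of $E_0$, which we refine to a Borel reduction $(\ell_i)$. Let $s\ne0$ be the sum of the roots of $\fp$. Then the roots of $\fp$ are the $\gamma$ with $(s,\gamma)\geq0$, the numbers $b_i=(s,\beta_i)$ are non-negative, and $\deg\fp=(s,\delta)$. Put $b=\max b_i$. We claim that
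\begin{equation}\label{weights}
(s,\bar\alpha_0)\geq\tfrac12mb,\qquad (s,\bar\alpha_i)\geq-\tfrac12b,\qquad (s,\bar\alpha)\geq0\ \text{ otherwise},\qquad \sigma_i\le1 .
\end{equation}
The second and third inequalities hold because every $\varphi_\alpha$ is non-zero and lies in $\fp\otimes K$.

If $m\geq2$, the form $\varphi_0$ is irreducible over $\C(\Sigma)$, so it has non-zero image in $L_0\otimes(V_1/\ell_1)^m$. Thus $(s,\alpha_0)\geq0$, which is the first inequality. If $m=1$, then over $\C(C)$ the cube has the form \eqref{cube}, with $v_i$ and $v_i'$ Galois conjugate. Neither of them lies in $\ell_i$. So for every ordering $i,j,k$ of the indices, $\varphi_0$ has non-zero image in $L_0\otimes V_i/\ell_i\otimes V_j/\ell_j\otimes V_k$. This gives $(s,\bar\alpha_0)\geq\frac12(b_i+b_j-b_k)$, and we choose $k$ with $b_k$ minimal.

For $m\le2$, the non-zero map $\pi^*\ell_i\to\cL_i$ gives $\sigma_i\le1$. For $m=3$, the line bundle $L_0\otimes(V_1/\ell_1)^3$ has a non-zero section and degree $\frac12(1-3\sigma_1)$. This proves \eqref{weights}.

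The Gram matrix of the $\bar\alpha$ is positive definite with non-positive entries off the diagonal, so its inverse has non-negative entries. By \eqref{slopes}, all $x_\alpha$ are positive. Moreover
\[
(\bar\alpha_0,\bar\alpha_0)=2m-\tfrac12m^2|J|\le\tfrac12m^2,\qquad (\bar\alpha_0,\bar\alpha_i)=-\tfrac12m ,
\]
so that $u_0\le\frac m2\big(mx_0-\sum_{i\geq1}x_i\big)$. If $b>0$, then \eqref{slopes}--\eqref{weights} give
\[
\deg\fp\ \le\ \tfrac12|J|\,b-\tfrac12b\Big(mx_0-\sum_{i\geq1}x_i\Big)\ \le\ b\Big(\frac{|J|}2-\frac{u_0}m\Big)\ <\ 0 .
\]
If $b=0$, the numbers $(s,\bar\alpha)$ are non-negative and not all zero, and again $\deg\fp<0$.
\end{proof}

\subsection{Characteristic classes}

\begin{Lemma}\label{degrees}
Every $d\in\pi_1(G)$ is the topological type of $E$ for some choice of the $k_i$.
\end{Lemma}

\begin{proof}
There is nothing to prove for $G_2$, $F_4$ and $E_8$. In general the type is the class of $\delta$ modulo coroots, and by \eqref{delta} it depends only on the $u_\alpha$ and on the parities of the $\sigma_i$. Raising $k_i$ by one lowers $u_i$ by $\frac12$ if $\alpha_i$ exists. It changes the parity of $\sigma_i$, and also that of $\sigma_3$ if $m=1$. Writing $\omega$ for fundamental coweights, the class of $\delta$ therefore changes by
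\[
\omega_{\beta_1}-\omega_{\alpha_0}\quad(m=2),\qquad\qquad \omega_{\beta_i}-\omega_{\beta_3}\quad(m=1).
\]
In types $B_n$, $C_n$, $E_6$ and $E_7$ the group $\pi_1(G)$ has prime order, and one of these classes is non-zero. In type $D_n$ they are the vector class and a spinor class. So they generate $\pi_1(G)$, which has order at most four, and four consecutive values of each $k_i$ suffice.
\end{proof}

These results combine into the following description of an open part of the fixed locus. We denote by $B$ the coarse moduli space of double covers of $\Sigma$ with two branch points, and by $\iota$ the involution of such a cover.

\begin{Theorem}\label{fixed}
For every $d\in\pi_1(G)$, the fixed locus $\M^{\C^*}$ has an open subset $\cF$ of stable points such that:
\begin{itemize}
\item[(I)] for $m\le2$, $\cF$ is the family over $B$ with fibres $\big(\prod_{i\in I}Q_i\big)/\iota$;
\item[(II)] for $m=3$, $\cF$ is the Hurwitz space of connected triple covers of $\Sigma$ simply branched at two points.
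\end{itemize}
\end{Theorem}

\begin{proof}
Let $(E,\Phi)$ be a stable fixed point with $\Phi\neq0$. The automorphisms of $E$ which rescale $\Phi$ form a finite extension of $\C^*$. So there is a unique $\zeta'\in H^0(\ad E)$ with $[\zeta',\Phi]=\Phi$, and it is semisimple with rational eigenvalues. Since $\ad\Phi$ is injective on $H^0(\ad E)$, the section $\zeta'$ varies algebraically in reduced families, and its conjugacy class is locally constant. The points at which $\zeta'$ is conjugate to $\zeta$ thus form an open subset of $\M^{\C^*}$.

On this subset $\zeta'$ reduces $E$ canonically to $G_0$. It is therefore the coarse moduli space of the pairs $(E_0,\varphi)$ which give stable Higgs bundles of type $d$. Regularity and the choice of the $k_i$ are open conditions, so the theorem follows from Propositions \ref{data} and \ref{stable} and Lemma \ref{degrees}.
\end{proof}

\section{Two variations of hypergeometric type}\label{hyper}

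We next study the two variations which will appear when $\cF$ degenerates. Here $\lambda$ ranges over a Zariski open subset of $\C$.

\subsection{An elliptic surface}\label{elliptic}
Fix distinct $p_1,\dots,p_4\in\C$, and put
\[
f(x)=(x-p_1)(x-p_2)(x-p_3),\qquad h(y)=f(y)(y-p_4)(y-\lambda).
\]
Let $U_\lambda$ be the space of ordered pairs $(x,y)$ of distinct points of $\C\setminus\{h=0\}$. Let $\chi$ be the rank one local system on $U_\lambda$ defined by $\sqrt{(x-y)f(x)h(y)}$.

We need the following case of Katz's theory of middle convolution \cite[\S\S2.8--2.9 and Ch.~6]{Ka}. Let $\mathbb G$ be an irreducible local system of rank at least two on the complement of a finite set $Z\subset\C$. Then the groups $H^1(\PP^1,j_*(\mathbb G\otimes\sqrt{y-\lambda}))$ form an irreducible local system on $\C\setminus Z$. At each point of $Z$, its quotient by the invariants of local monodromy is the corresponding quotient of $\mathbb G$, tensored with the sign character.

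\begin{Proposition}\label{so6}
The local system $H^2_!(U_\lambda,\chi)$ contains a variation which is not of Shimura type.
\end{Proposition}

\begin{proof}
The surface $w^2=(x-y)f(x)h(y)$ is a double cover of $\PP^1\times\PP^1$. Its branch curve has bidegree $(4,6)$, and has only nodes and ordinary triple points. Hence the minimal resolution $Y_\lambda$ has $h^{2,0}=2$. The map $y$ is an elliptic fibration with non-constant $j$-invariant. Its singular fibres are of type $I_2^*$ at $p_1,p_2,p_3$, and of type $I_0^*$ at $p_4,\lambda$.

Let $\VV\subset H^2(Y_\lambda)$ be the orthogonal complement of a section and of the components of fibres. It contains $H^{2,0}$, and by the Leray spectral sequence
\[
\VV=H^1\big(\PP^1,j_*(\mathbb G\otimes\sqrt{y-\lambda})\big),\qquad \dim\VV=2\cdot5-4=6 .
\]
Here $\mathbb G$ is the irreducible local system formed by the $H^1$ of the curves $w^2=(x-y)f(x)f(y)(y-p_4)$. At each $p_i$, both eigenvalues of its local monodromy are $-1$.

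By Katz's theorem, the monodromy group of $\VV$ is irreducible and generated by unipotent elements. Its Zariski closure is thus a connected irreducible subgroup of $SO(6)$. The connected irreducible subgroups of $SL(6)$ other than $SL(6)$, $Sp(6)$ and $SO(6)$ come from $\Sym^5\C^2$, $\Sym^2\C^3$, $\C^2\otimes\C^3$ and $\C^2\otimes\Sym^2\C^2$. None of these is orthogonal, so $\fh=\mathfrak{so}(6)=\Lambda^2\VV$. A non-zero element of $\Lambda^2H^{0,2}$ maps $F^2$ onto $H^{0,2}$, which violates \eqref{star}.

Finally, let $Y^\circ\subset Y_\lambda$ be the preimage of $U_\lambda$. The kernel of $H^2(Y_\lambda)\to H^2(Y^\circ)$ is spanned by classes of curves, and its orthogonal complement is the image of $H^2_c(Y^\circ)$. The irreducible variation $\VV$ has $h^{2,0}\neq0$, so it meets this kernel trivially and is orthogonal to it. As $\VV$ is odd under $w\mapsto-w$, it embeds in $H^2_!(U_\lambda,\chi)$.
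\end{proof}

\subsection{A Dotsenko--Fateev integral}\label{DFsection}
Now put $f(y)=y(y-1)(y-\lambda)$, and let $U_\lambda$ be the space of unordered pairs $\{y_1,y_2\}$ of distinct points of $\C\setminus\{0,1,\lambda\}$. Write
\[
\Delta=(y_1-y_2)^2,\qquad R=f(y_1)f(y_2),
\]
and let $\chi$ be the rank one local system whose cohomology is represented by rational forms multiplied by $\Delta^{-1/3}R^{-1/2}$. Its periods are integrals of the kind studied in \cite{DF}.

\begin{Proposition}\label{sl3}
The local system $\VV=H^2_!(U_\lambda,\chi)$ is a variation which is not of Shimura type.
\end{Proposition}

\begin{proof}
In the coordinates $\xi_1=y_1+y_2$ and $\xi_2=y_1y_2$, the space $U_\lambda$ is the complement in $\PP^2$ of a conic and four tangent lines, one of them at infinity. Consider
\[
\omega=\Delta^{-1/3}R^{-1/2}\,d\xi_1\wedge d\xi_2,\qquad \omega'=\Delta^{-2/3}R^{-1/2}\,d\xi_1\wedge d\xi_2 .
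\]
Their orders of pole along the conic, the finite lines and the line at infinity are $(\frac13,\frac12,\frac56)$ and $(\frac23,\frac12,\frac16)$ respectively. Blowing up each point of tangency twice gives a boundary with normal crossings, and the orders along the exceptional curves are $\pm\frac16$ and $\pm\frac13$.

None of these orders is an integer, so $H^*_c(U_\lambda,\chi)=H^*(U_\lambda,\chi)$. Since $U_\lambda$ is affine with Euler characteristic $3$, it follows that $\VV$ is pure of weight two and has rank three. All the orders are less than one, so $\omega$ and $\omega'$ are holomorphic on a smooth projective model of the cyclic cover defined by $\chi$. Hence $\omega$ and $\overline{\omega'}$ give non-zero classes in $\VV^{2,0}$ and $\VV^{0,2}$.

For $0<\lambda<1$, the triangles $\{0<y_1<y_2<\lambda\}$ and $\{\lambda<y_1<y_2<1\}$ are locally finite twisted cycles. Up to constants, the periods $\Pi_1,\Pi_2$ of $\omega$ over them are the convergent integrals of $(y_2-y_1)^{1/3}|R|^{-1/2}dy_1dy_2$. Rescaling the $y_i$ by $\lambda$ shows that $\Pi_1$ is $\lambda^{1/3}$ times a function which is holomorphic and non-zero at $0$. As $\lambda\to0$,
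\[
\Pi_2\le\int_\lambda^1\frac{dy_1}{\sqrt{|f(y_1)|}}\int_\lambda^1\frac{(y_2-\lambda)^{1/3}\,dy_2}{\sqrt{|f(y_2)|}}=O(|\log\lambda|),
\]
and the region $2\lambda<y_1<\frac13$, $y_2>\frac23$ gives a lower bound of the same order. By the regularity of the Gauss--Manin connection, the leading term of $\Pi_2$ is a multiple of $\log\lambda$.

The monodromy of the periods around $0$ thus has an eigenvalue $e^{2\pi i/3}$ and a unipotent block of size two. So $\fh$ contains a nilpotent element of rank one. Moreover the periods of $\omega$ span a space of dimension three, so $\omega$ lies in no proper flat subbundle. In particular $F^2$ is not flat, and Griffiths transversality forces the Hodge numbers to be $(1,1,1)$.

A semisimple subalgebra of $\mathfrak{sl}(3)$ with a nilpotent element of rank one is either $\mathfrak{sl}(3)$, or $\mathfrak{sl}(2)$ acting on $\C^2\oplus\C$. In the second case (H1) would place the line $F^2$ in one of two flat summands, which we have excluded. So $\fh=\mathfrak{sl}(3)$, and $\fh\cdot F^2\not\subset F^1$.
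\end{proof}

\section{Extension data and non-abelian motives}\label{degeneration}

It remains to find the variations of Section \ref{hyper} in the cohomology of the fixed loci of Section \ref{spectral}. We first replace $\cF$ by a local system on a configuration space, and then compute this local system near a nodal curve.

\subsection{Configuration spaces}
We define a space $\Conf(\Sigma)$, a finite covering space $X\to\Conf(\Sigma)$ and a local system $\FF$ with finite monodromy on $\Conf(\Sigma)$.
\begin{itemize}
\item For $m=3$, let $\Conf(\Sigma)$ consist of unordered pairs $\{y_1,y_2\}$ of distinct points. Let $X=\cF$, and let $\FF$ consist of the functions on the fibres of $X$.
\item For $m\le2$, let $\Conf(\Sigma)$ consist of two unordered pairs $\{x_1,x_2\}$ and $\{y_1,y_2\}$, all four points being distinct. Let $X$ parametrize isomorphism classes of double covers $C$ branched at $y_1,y_2$, together with points $c_1,c_2\in C$ over $x_1,x_2$. Let $\FF$ consist of the functions on the fibres which are odd under $c_1\mapsto\iota c_1$, or equivalently under $c_2\mapsto\iota c_2$.
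\end{itemize}

\begin{Lemma}\label{conf}
We have $H^*_!(\Conf(\Sigma),\FF)\prec H^*_!(\cF)$.
\end{Lemma}

\begin{proof}
For $m=3$ the two sides are equal, so let $m\le2$. The odd part $\mathcal V$ of $H^1(C)$ is defined over $B$ up to sign, and $\Lambda^2\mathcal V$ is a local system on $B$. Since $k_1\geq2$, cup product embeds $\Lambda^2\mathcal V$ in $H^2(Q_1)^\iota$. The map $\cF\to B$ underlies a smooth projective morphism of smooth Deligne--Mumford stacks. By Deligne's decomposition \cite{D1} and semisimplicity, $\Lambda^2\mathcal V[-2]$ is a direct summand of the direct image of the constant sheaf. Hence $H^2_!(B,\Lambda^2\mathcal V)$ is a summand of $H^4_!(\cF)$.

Let $\bar X\to B$ be the family with fibres $\Sym^2C/\iota$. It is a double cover of $B\times\Sym^2\Sigma$ which contains $X$ as an open set, and its covering involution extends $c_1\mapsto\iota c_1$. The odd cohomology of a fibre is $\Lambda^2\mathcal V$, placed in degree two. So the odd part of $H^*_!(\bar X)$ is $H^{*-2}_!(B,\Lambda^2\mathcal V)$, which by the same splitting is a summand of $H^*_!(\cF)$ in every degree. The odd part of $H^*_!(X)$ is a subquotient of it, and equals $H^*_!(\Conf(\Sigma),\FF)$.
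\end{proof}

\subsection{The extension data}
A smooth curve $\Sigma$ near a nodal curve $\Sigma_\lambda$ is obtained topologically by removing small discs around the preimages of the nodes, and gluing the boundary circles in pairs. Any compact set of configurations in the smooth locus $\Sigma_\lambda^{sm}$ is thereby carried into $\Conf(\Sigma)$. So we may speak of the restriction of $\FF$ to $\Conf(\Sigma^{sm}_\lambda)$.

\smallbreak
\noindent{\bf The case $m\le2$.}
We use the notation of Section \ref{elliptic}. Let $P$ be a copy of $\PP^1$, on which we identify $p_1$ with $p_2$, and $p_4$ with $\lambda$. Let $\tilde P$ be a second copy, and fix a monic polynomial $\tilde f$ of degree $2g-3$ with simple roots. Attach one of these roots to $p_3$, and identify the others in pairs. This gives a stable curve $\Sigma_\lambda$ of genus $g$.

Let $\tilde U$ be the space of ordered pairs of distinct points of $\C\setminus\{\tilde f=0\}$, and let $\tilde\chi$ be defined by $\sqrt{(x-y)\tilde f(x)\tilde f(y)}$. The associated double cover of $\PP^1\times\PP^1$ has only rational double points, and it carries the holomorphic form $dx\wedge dy/w$ because $g\geq3$. As at the end of the proof of Proposition \ref{so6}, this gives
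\begin{equation}\label{nonzero}
H^2_!(\tilde U,\tilde\chi)\neq0 .
\end{equation}
Placing $(x_1,y_1)$ on $P$ and $(x_2,y_2)$ on $\tilde P$, we view $U_\lambda\times\tilde U$ as an open subset of $\Conf(\Sigma_\lambda^{sm})$.

\begin{Lemma}\label{glue2}
The restriction of $\FF$ to $U_\lambda\times\tilde U$ contains $\chi\boxtimes\tilde\chi$.
\end{Lemma}

\begin{proof}
Consider the double covers of $\Sigma$ whose restrictions to $P$ and $\tilde P$, with the discs removed, are isomorphic to
\begin{equation}\label{pieces}
w^2=(x-y_1)f(x)\qquad\text{and}\qquad w^2=(x-y_2)\tilde f(x).
\end{equation}
Such covers exist, since the monodromies on the two sides of each node agree. They define a union $X'$ of components of the restriction of $X$.

Let $p\in P$ be a preimage of a node. Over the circle around $p$, a choice of $\sqrt{p-y_1}$ identifies the first cover in \eqref{pieces} with the cover $v^2=f(x)$, which does not depend on $y_1$. The same applies on $\tilde P$. Fix a gluing of these reference covers at each node. At a node $\nu=\{p,p'\}$, a gluing of the covers \eqref{pieces} is then a pair of such choices up to a common sign. In other words it is a number $\tau_\nu$ with
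\[
\tau_\nu^2=(p-y)(p'-y'),
\]
where $y,y'\in\{y_1,y_2\}$ lie on the same components as $p,p'$.

Given a point of $X'$, choose isomorphisms of its two restrictions with \eqref{pieces}. We obtain the numbers $\tau_\nu$, and the values $w_1,w_2$ of $w$ at $c_1,c_2$. Changing one of the two isomorphisms reverses the sign of one $w_i$ and of $\tau_\nu$ at the separating node, and nothing else. Hence $\theta=w_1w_2\prod_\nu\tau_\nu$ is a well-defined continuous function on $X'$. It is odd under $c_1\mapsto\iota c_1$, and
\[
\theta^2=(x_1-y_1)f(x_1)h(y_1)\cdot(x_2-y_2)\tilde f(x_2)\tilde f(y_2).
\]
Dividing $\theta$ by a local square root of the right-hand side, and extending by zero, gives local sections of $\FF$. They span a copy of $\chi\boxtimes\tilde\chi$.
\end{proof}

\noindent{\bf The case $m=3$.}
We use the notation of Section \ref{DFsection}. On $P=\PP^1$ identify $0$ with $1$, and attach $\lambda$ and $\infty$ to two points of a fixed smooth curve $\tilde\Sigma$ of genus $g-2$. This again gives a stable curve $\Sigma_\lambda$ of genus $g$, and $U_\lambda$ is open in $\Conf(\Sigma_\lambda^{sm})$.

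\begin{Lemma}\label{glue3}
The restriction of $\FF$ to $U_\lambda$ contains $\chi$.
\end{Lemma}

\begin{proof}
A $3$-cycle is the commutator of two transpositions, and $g-2\geq1$. So $\tilde\Sigma$ has a triple cover with monodromy group $\mathfrak S_3$ which is totally ramified over the point attached to $\infty$, and unramified elsewhere. Fix one; it has no non-trivial automorphisms. Consider the triple covers of $\Sigma$ which restrict to it and have trivial monodromy around the node $\{0,1\}$. They define a non-empty union $X'$ of components of the restriction of $X$.

Over $P$, such a cover extends to a cover of $\PP^1$ which is simply branched at $y_1,y_2$ and totally branched at $\infty$. It therefore has the form $x=z^3+bz+c$, where $z$ is unique up to a cube root of unity, and its discriminant is
\begin{equation}\label{disc}
-4b^3-27(c-x)^2=-27(x-y_1)(x-y_2).
\end{equation}
Fix a branch of $x^{1/3}$ on the boundary circle of the cover of $\tilde\Sigma$ at the node $\infty$. The gluing at this node singles out the coordinate $z$ which is asymptotic to $x^{1/3}$. Thus $b$ is a continuous function on $X'$, and \eqref{disc} gives $b^3=-\frac{27}{16}\Delta$.

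The gluing at $\lambda$ orders the three values $z_j$ of $z$ over $\lambda$, once the sheets of the fixed cover have been ordered. The gluing at $\{0,1\}$ matches the values over $0$ with those over $1$. Hence the product $\tau$ of the three expressions $\prod_{j<k}(z_j-z_k)$ over $0$, $1$ and $\lambda$ is well defined on $X'$, and \eqref{disc} gives $\tau^2=-27^3R$. So $b\tau$ is, up to a constant, a branch of $\Delta^{1/3}R^{1/2}$ on $X'$. Thus $\chi$ becomes trivial on $X'$, and therefore occurs in $\FF$.
\end{proof}

\subsection{Specialization}
Let $(\Omega_\lambda,\rho)$ denote $(U_\lambda\times\tilde U,\chi\boxtimes\tilde\chi)$ if $m\le2$, and $(U_\lambda,\chi)$ if $m=3$. By Propositions \ref{so6} and \ref{sl3}, together with \eqref{nonzero} and the K\"unneth formula, $H^*_!(\Omega_\lambda,\rho)$ contains a variation $\VV$ which is not of Shimura type.

\begin{Proposition}\label{special}
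Let $\HH$ be an integral variation on $S$ with $H^*_!(\Conf(\Sigma),\FF)\prec\HH$. Then $\HH$ is not of Shimura type.
\end{Proposition}

\begin{proof}
After a dominant base change, every constituent of $H^*_!(\Conf(\Sigma),\FF)$ occurs in $\HH$. By stable reduction we may also assume that the family of curves extends to a stable family over a smooth compactification $\bar S$. Then $\bar S$ surjects onto the moduli space of stable curves. Choose an irreducible subvariety of $\bar S$ dominating the curve traced by the $\Sigma_\lambda$, and blow up to replace it by a divisor $D$. Passing to an \'etale neighbourhood of a general point of $D$, we may assume that $D=\{t=0\}$ is smooth, that $S=\bar S\setminus D$, and that the curves over $D$ are the $\Sigma_\lambda$ for a non-constant function $\lambda$ on $D$.

Let $u:\mathcal U\to\bar S$ be the relative configuration space of the smooth loci of the fibres. This is a smooth morphism, and $\FF$ is a local system with finite monodromy on $u^{-1}(S)$. After extracting a root of $t$, the variation $\HH$ has unipotent monodromy around $D$, and $\FF$ extends to a local system on $\mathcal U$. Its restriction over $D$ is $\psi\FF$, and on each fibre this is the restriction considered in Lemmas \ref{glue2} and \ref{glue3}.

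The natural maps of nearby cycles
\[
Ru_!\,\psi\FF\longrightarrow\psi\,Ru_!\FF\longrightarrow\psi\,Ru_*\FF\longrightarrow Ru_*\,\psi\FF
\]
compose to the map which forgets supports. Hence, on a dense open subset of $D$, the local system $H^*_!(\Conf(\Sigma^{sm}_\lambda),\FF)$ is a subquotient of $\psi H^*_!(\Conf(\Sigma),\FF)$.

By the two lemmas, the fibrewise homomorphisms $\rho\to\FF|_{\Omega_\lambda}$ form a non-zero local system on $D$. It has finite monodromy, so over a finite cover of $D$ the system $\rho$ is a direct summand of $\FF|_{\Omega_\lambda}$. As $\psi$ is exact, we obtain over $D$
\[
\VV\ \prec\ H^*_!(\Omega_\lambda,\rho)\ \prec\ H^*_!(\Conf(\Sigma_\lambda^{sm}),\FF)\ \prec\ \Gr^W\psi\HH .
\]
If $\HH$ were of Shimura type, Lemmas \ref{limit} and \ref{shimura}(a) would show that $\VV$ is too, a contradiction.
\end{proof}

We can now prove the result announced in the introduction.

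\begin{Theorem}\label{main}
Let $G$ be a connected complex reductive group with a simple factor not of type A, let $d\in\pi_1(G)$, and let $g\geq3$. Put $\M=\M_G^d(\Sigma)$.
\begin{itemize}
\item[(I)] As $\Sigma$ varies in moduli, neither $\Gr^WH^*(\M)$ nor $\Gr^WI\!H^*(\M)$ is of Shimura type.
\item[(II)] For very general $\Sigma$, neither $H^*(\M,\Q)$ nor $I\!H^*(\M,\Q)$ is of abelian type. In particular, the motive of $\M$ is not abelian.
\end{itemize}
\end{Theorem}

\begin{proof}
Let $\HH$ be either of the two variations. If $G$ is simple and adjoint, then Theorem \ref{fixed} and Lemmas \ref{localization} and \ref{conf} give
\[
H^*_!(\Conf(\Sigma),\FF)\prec H^*_!(\cF)\prec\HH ,
\]
and (I) follows from Proposition \ref{special}.

In general there is a central isogeny $G\to G'$, with finite kernel $Z$, onto a product of a torus and of adjoint simple groups. The induced map $\M_G^d\to\M^d_{G'}$ is finite and surjective, and its fibres are the orbits of $H^1(\Sigma,Z)$. So the cohomology and the intersection cohomology of $\M^d_{G'}$ are direct summands of those of $\M_G^d$. Now (I) follows from the K\"unneth formula and Lemma \ref{shimura}(a). Finally, (II) follows from (I) and Lemma \ref{shimura}(b).
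\end{proof}

\begin{Remark}
The singularities of $\M$ play no part in the argument. For $G$ simple and adjoint, the proof applies to every $\C^*$-invariant open subset containing $\cF$, for instance to the stable locus.
\end{Remark}

\section{Concluding remarks}\label{conclusion}

We keep the hypotheses of Theorem \ref{main}, and return to the results in type A recalled in the introduction.

\subsection{Generators of the cohomology ring}
Markman's generators are K\"unneth components of Chern classes on $\Sigma\times\M$. Outside type A, no enlargement of this kind of generating set is sufficient.

\begin{Corollary}
For very general $\Sigma$, the ring $H^*(\M,\Q)$ is not generated by the K\"unneth components of Chern classes of algebraic vector bundles on $Y\times\M$, where $Y$ ranges over all products of smooth projective curves and abelian varieties.
\end{Corollary}

\begin{proof}
These components span images of Tate twists of the $H_*(Y)$. The subring they generate is a quotient of a sum of tensor products of such Hodge structures, so it is of abelian type.
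\end{proof}

\subsection{Mapping class groups}
Let $G$ be semisimple. The homeomorphism between $\M$ and the corresponding component $\mathcal R$ of the character variety holds in families \cite{S1,S2}. So the monodromy of $H^*(\M)$ is the action of the mapping class group on $H^*(\mathcal R)$.

\begin{Corollary}
Let $C\to\Sigma$ be a finite cover branched over $n\geq0$ marked points. Let $\Gamma$ be a subgroup of finite index in the mapping class group of the marked surface, with a lift to the mapping class group of $C$. Then some irreducible $\Gamma$-constituent of $H^*(\mathcal R,\C)$ occurs in no tensor power of $H^1(C,\C)$.
\end{Corollary}

\begin{proof}
We may shrink $\Gamma$ so that it is the fundamental group of a smooth variety covering the moduli space of marked curves, over which $H^1(C)$ is a variation of weight one. This variation and its tensor powers satisfy \eqref{star}. The claim follows from Lemma \ref{shimura}(a) and Theorem \ref{main}(I).
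\end{proof}

\subsection{Finite fields}
Let $\mathcal S$ be an integral scheme, flat and of finite type over $\mathbb Z[1/\ell]$, carrying a family of genus $g$ curves which dominates the moduli space. Fix a model over $\mathcal S$ of the family of spaces $\M$, and any abelian scheme $A\to\mathcal S$. For example, $A$ may be a product of Jacobians of covers of the curve.

\begin{Corollary}
For a dense set of closed points $s\in\mathcal S$, some Frobenius eigenvalue on $H^*(\M_{\bar s},\Q_\ell)$ is not a root of unity times a product of Weil numbers of $A_s$.
\end{Corollary}

\begin{proof}
Otherwise we may shrink $\mathcal S$ so that it is smooth, the cohomology groups form a lisse sheaf, and every eigenvalue at every closed point has this form. The number of factors is bounded by the weights. The roots of unity have bounded degree over $\Q_\ell$, and hence bounded order. We thus have a Zariski closed condition, invariant under conjugation, on pairs of automorphisms of $H^*(\M)$ and $H^1(A)$. By Chebotarev's theorem it holds on all of $\pi_1(\mathcal S)$.

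It therefore holds on the Zariski closure of the monodromy group of $\Gr^WH^*(\M)\oplus H^1(A)$ over a component of $\mathcal S_\C$. The subgroup acting trivially on $H^1(A)$ is reductive, and its elements have only roots of unity as eigenvalues, so it is finite. By (H2), the monodromy algebra of the sum then embeds in $\End H^1(A)$ as a Hodge structure. This gives \eqref{star} for $\Gr^WH^*(\M)$, contrary to Theorem \ref{main}(I).
\end{proof}

\subsection{Genus two}
The assumption $g\geq3$ is used in \eqref{slopes} and in the construction of the nodal curves $\Sigma_\lambda$. We do not know whether Theorem \ref{main} holds in genus two.

\end{document}
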